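# Stability of the quenched invariance principle for random walks in random environments admitting an invariant density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random walks on $\mathbb Z^d$, $d\ge3$, whose transition probabilities are local functions of an i.i.d. field. We prove that an invariant density with sufficiently many positive and negative moments implies the quenched invariance principle, and that the existence of such a density is an open condition on the environment. In particular, the invariance principle for local environments with a bounded cycle representation, such as random conductances of any finite contrast, survives every small local perturbation. No symmetry is assumed, and the perturbed walk may or may not be ballistic.

## 1. Introduction and summary

We study the following class of random walks in random environments (RWRE's).

Fix a dimension $d\ge3$, an integer $R\ge1$ and a number $\kappa\in(0,1)$. Write $|\cdot|$ for the maximum norm and $B(x,r)$ for its closed lattice balls. Let $\xi=(\xi_x)_{x\in\mathbb Z^d}$ be independent and uniform on $[0,1]$, with law $\mathbb P$ and shifts $T_x$. For a random variable $F$, we write $F(x):=F(T_x\xi)$.

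A *rule* is a Borel map $p=(p_z)_{|z|\le R}$ from $[0,1]^{B(0,R)}$ to the probability vectors on $B(0,R)$. It defines the transition kernel
$$P(x,x+z):=p_z\big((\xi_{x+y})_{|y|\le R}\big).$$
Given $\xi$, let $(X_n)$ be the Markov chain with this kernel and $X_0=0$. Its law is the *quenched* law.

***Assumption.*** *For every $\xi$, every $x$ and every lattice unit vector $e$, there is a path from $x$ to $x+e$ with at most $R$ steps, each of probability at least $\kappa$.*

Let $\mathcal R=\mathcal R(R,\kappa)$ be the set of rules satisfying this assumption, with the distance $\mathbb E\sum_z|p_z-p'_z|$. An *invariant density* is a random variable $\pi\ge0$ with $\mathbb E\pi=1$ and $\sum_x\pi(x)P(x,y)=\pi(y)$ a.s. Equivalently, $\mathbb Q:=\pi\mathbb P$ is invariant for the environment viewed from the particle.

***Remarks.*** Every uniformly elliptic nearest-neighbor i.i.d. environment is given by a rule. Some transition probabilities may vanish. Since $\xi_x$ can be split into independent parts, a perturbation of a rule may use additional randomness. Rules that differ greatly, but only on a rare local event, are close in $\mathcal R$.

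***Examples.***

(a) *Bounded cycle representations.* Deuschel and Kösters [9] place weights on the translates of finitely many oriented cycles. The walk crosses an edge with probability proportional to the total weight of the cycles containing it. They assume strong irreducibility, and that the total weight $W$ of the cycles through the origin is bounded away from $0$ and $\infty$. If the weights depend on finitely many $\xi_x$, this is a rule in $\mathcal R$ for suitable $R,\kappa$, and $\pi=W/\mathbb EW$. Random conductances and their square triangle model are special cases.

(b) *Doubly stochastic rules.* Here $\pi=1$. All homogeneous walks in $\mathcal R$ belong to this class.

(c) *Perturbations.* Let $p$ be as in (a) or (b), let $\tilde p$ be any rule, and put $p^\delta:=(1-\delta)p+\delta\tilde p$. In general $p^\delta$ has no explicit invariant density, however small $\delta$ is.

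We say that the *quenched invariance principle* holds with velocity $v$ if, for $\mathbb P$-a.e. $\xi$, the polygonal interpolations of $k/n\mapsto(X_k-kv)/\sqrt n$ converge in quenched law to a Brownian motion with a deterministic, non-degenerate covariance matrix.

Deuschel and Kösters proved this for (a), even with general ergodic weights. Their argument starts from the explicit invariant density, and then uses the cycles again for a sector condition and a Gaussian bound. Two questions arise. Is an invariant density enough by itself? And does the result survive when the algebraic structure is destroyed, as in (c)? We answer both positively for rules, under a moment condition on the density.

**Theorem 1.1.** *There is $q_0=q_0(d)$ with the following property. Suppose that $p\in\mathcal R$ has an invariant density $\pi$ with $\mathbb E[\pi^{q_0}+\pi^{-q_0}]<\infty$. Then $p$ has a neighborhood $U$ in $\mathcal R$ such that:*

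(a) *Every $p'\in U$ has a unique invariant density $\pi'$. All positive and negative moments of $\pi'$ are finite, and $p'\mapsto\pi'$ is continuous into $L^q(\mathbb P)$ for every $q<\infty$.*

(b) *For every $p'\in U$, the walk is a.s. transient and satisfies the quenched invariance principle with velocity $v':=\mathbb E[\pi'\sum_zzp'_z]$.*

(c) *If $v$ is the velocity of $p$ and $\chi$ is its corrector function, constructed in Section 5, then*
$$v'-v=\mathbb E\Big[\pi'\sum_z(p'_z-p_z)\big(z+\chi(z)\big)\Big].$$

**Corollary 1.2.** *In Example (c), there is $\delta_0=\delta_0(p,R)>0$ such that for every rule $\tilde p$ and every $\delta\le\delta_0$, the walk with rule $p^\delta$ is transient, has an invariant density with all positive and negative moments, and satisfies the quenched invariance principle. Its velocity is*
$$v+\delta\,\mathbb E\Big[\pi\sum_z(\tilde p_z-p_z)\big(z+\chi(z)\big)\Big]+o(\delta).$$

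The earlier invariance principles closest to ours are of three kinds.

The first kind uses an exact structure. This may be balance [18], reversibility [23], a cycle representation [9, 10], double stochasticity [17, 26], or several non-random coordinates [5]. Each of these is destroyed by a generic perturbation.

The second kind treats small perturbations of a homogeneous walk by renormalization. Bricmont and Kupiainen [8] did this for isotropic i.i.d. environments in $d\ge3$. Later work covers diffusions [25], their invariant measure [12], exit laws [6, 3], and certain anisotropic walks [2]. All these results impose symmetries on the law which force the velocity to vanish.

The third kind assumes ballisticity, as in [4]. For small perturbations of simple random walk, ballisticity was obtained in [24] when the mean drift is not too small.

In Theorem 1.1 the unperturbed environment may be strongly disordered, no symmetry is needed, and the cases $v'=0$ and $v'\ne0$ are treated together. Even for perturbations of simple random walk, it removes the isotropy assumption of [8]. Part (c) extends to general local perturbations the linear response known for tilted conductances [13] and for balanced or ballistic environments [15]. The recent general theorems on the zero–one law and on ballisticity [20] concern the first-order behavior of the walk, and we do not use them.

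We do not prove that every rule has an invariant density. That problem remains open, and our argument says nothing about $d=2$. Also, some independence is needed, because ergodic environments with bounded drift derived from a rough potential can be subdiffusive in every dimension [11].

The proof rests on a finite-size criterion. For real $L\ge2$, set
$$P_L:=(1-1/L)P,\qquad G_L:=\sum_{n\ge0}P_L^n,\qquad \pi_L(y):=\frac1L\sum_xG_L(x,y).$$
We write $\pi_L$ also for the random variable $\pi_L(0)$.

**Proposition 1.3.** *There are $\rho_0$ and $\Gamma$, depending only on $d$, such that for every sufficiently large $L_0$ there is $L_1=L_1(d,R,\kappa,L_0)$ with the following property. If $p\in\mathcal R$ satisfies*
$$\mathbb E\,e^{\rho_0|\log\pi_L|}\le L^\Gamma\qquad\text{for all }L\in[L_0,L_1],\tag{1.1}$$
*then it has an invariant density $\pi$, and $\pi_L^{\pm1}\to\pi^{\pm1}$ in every $L^q(\mathbb P)$, $q<\infty$. The convergence is uniform over the rules satisfying (1.1).*

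There are two main ingredients:

- If $\pi_L$ and $1/\pi_L$ are at most a small power of $L$ with high probability, then $\pi_{L'}$ is comparable to $\pi_L$ for all $L'$ up to a large power of $L$. This follows from concentration and a continuity argument in $L'$. It loses moments.
- A very large or very small value of $\pi_L$ forces many disjoint annuli, in each of which the inward and outward fluxes are unbalanced. The van den Berg–Kesten–Reimer inequality then recovers more moments than were lost.

Neither step keeps track of an effective drift or diffusion matrix, which is why no symmetry is required. Bounding the effect of a single random variable by the gradient of a Green function is a standard idea in stochastic homogenization; see [14]. The passage from resolvent bounds to the invariance principle follows [19, 21].

Section 2 contains estimates for the Green function. Sections 3 and 4 supply the two ingredients and prove Proposition 1.3. The corrector function is constructed in Section 5, and Theorem 1.1 is proved in Section 6. Appendix A proves an elementary lemma, and Appendix B states the results that we quote.

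## 2. The upper bound on the Green function

Constants $c,C$ depend on $d,R,\kappa$ unless stated otherwise. A set is *connected* if it is connected by steps of length at most $R$. Put $|\nabla w(x)|^2:=\sum_i|w(x+e_i)-w(x)|^2$. We also apply the rule on the torus $(\mathbb Z/N\mathbb Z)^d$, $N\ge10R$, with i.i.d. variables indexed by the torus.

In both settings, $\pi_L=1/L+\pi_LP_L$, and $\sum_xP^n(x,y)\le(2Rn+1)^d$. Hence
$$\pi_LP-\pi_L=\frac{\pi_L-1}{L-1},\qquad \frac1L\le\pi_L\le CL^d.\tag{2.1}$$
Moreover $\mathbb E\pi_L=1$, and on the torus $\sum_x\pi_L(x)=N^d$.

By the Assumption, $G_L(x,y)$ changes by at most a factor $C$ when $x$ or $y$ moves one step. Therefore
$$|\log\pi_L(x)-\log\pi_L(y)|\le C|x-y|.\tag{2.2}$$
Replacing each lattice edge by a path from the Assumption, we obtain
$$\sum_x\pi_L(x)|\nabla w(x)|^2\le C\sum_{x,y}\pi_L(x)P(x,y)\big(w(y)-w(x)\big)^2.\tag{2.3}$$

Let $G_L^\circ$ and $\pi_L^\circ$ be defined by keeping only the terms $n\le L^2$ in $G_L$. Then $\pi_L^\circ(x)$ depends only on $\xi$ in $B(x,2RL^2)$. For large $L$,
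$$1/L\le\pi_L^\circ\le\pi_L\le\pi_L^\circ+e^{-L/2}.\tag{2.4}$$
This has two consequences for large $L$.

First, suppose that $N\ge L^3$, and couple the torus with $\mathbb Z^d$ by using the same variables in a fundamental cube centered at $0$. Then the two versions of $\pi_L(0)$ have ratio $1+O(e^{-L/3})$.

Second, for a finite set $B\subset\mathbb Z^d$, $s>0$ and $k\in\mathbb N$,
$$\mathbb P\Big(\#\{x\in B:|\log\pi_L(x)|>s+2\}>k(9RL^2)^d\Big)\le\big(\#B\cdot\mathbb P(|\log\pi_L|>s)\big)^k.\tag{2.5}$$
Indeed, on this event we can choose $k$ sites at mutual distance greater than $4RL^2$ with $|\log\pi_L^\circ|>s+1$. For fixed sites these conditions are independent, and each implies $|\log\pi_L|>s$.

A superscript $(z)$ refers to an arbitrary configuration $\xi^{(z)}$ that differs from $\xi$ only at $z$. The next lemma is proved in Appendix A.

**Lemma 2.1.** *For all $x,y,z$, we have $C^{-1}G_L(x,y)\le G_L^{(z)}(x,y)\le CG_L(x,y)$. The same comparison therefore holds for $\pi_L$.*

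We also need an energy estimate. Fix $y$, let $g:=G_L(\cdot,y)$, and let $w:=\min(g,s)$ with $s>0$. Then $P_Lw\le w$. Using $\pi_L-\pi_LP_L=1/L$, we get
$$\sum_{x,x'}\pi_L(x)P_L(x,x')(w(x')-w(x))^2\le2\sum\pi_Lw\,(w-P_Lw)\le2s\sum\pi_L(w-P_Lw)=\frac{2s}L\sum w.$$
Since $\sum w\le L\pi_L(y)$, (2.3) gives
$$\sum\pi_L|\nabla\min(g,s)|^2\le Cs\,\pi_L(y).\tag{2.6}$$

**Lemma 2.2.** *On a torus with $N\ge L$, suppose that $M^{-1}\le\pi_L\le M$ everywhere. Then for all $x,y$ and all $r\ge4R$,*
$$G_L(x,y)\le CM^2(1+|x-y|)^{-1/3},\tag{2.7}$$
$$\sum_{z:|z-y|>r}\big(\log\pi_L^{(z)}(y)-\log\pi_L(y)\big)^2\le CM^8r^{-1/3}.\tag{2.8}$$

**Proof.** Put $s:=g(x)$. The spatial mean of $g$ is $L\pi_L(y)/N^d\le M/N$, so (2.7) is clear if $s<2M/N$. Otherwise the mean of $\min(g,s)$ is at most $s/2$. The Sobolev inequality (B.1) and (2.6) then give
$$s^2\,(\#\{g\ge s\})^{1/3}\le s^2\,(\#\{g\ge s\})^{1-2/d}\le CM^2s.$$
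Away from $y$ we have $g=P_Lg$, so every site other than $y$ has a site within distance $R$ where $g$ is strictly larger. Following such sites from $x$ leads to $y$. Thus $\#\{g\ge s\}\ge\max(1,|x-y|/R)$, which proves (2.7).

The resolvent identity gives
$$\pi_L^{(z)}(y)-\pi_L(y)=\sum_{x\in B(z,R)}\pi_L^{(z)}(x)\big((P_L^{(z)}-P_L)g\big)(x).$$
The rows of $P_L^{(z)}-P_L$ sum to zero. By Lemma 2.1, it follows that
$$|\log\pi_L^{(z)}(y)-\log\pi_L(y)|\le CM^2\operatorname{osc}_{B(z,2R)}g.$$
If $|z-y|>r$, then (2.7) shows that $g\le s:=CM^2r^{-1/3}$ on $B(z,2R)$. The sum in (2.8) is therefore at most $CM^4\sum|\nabla\min(g,s)|^2\le CM^6s$. □

## 3. The comparison of different scales

Set $\gamma:=1/(500d^2)$ and $\varepsilon:=\gamma/100$.

**Proposition 3.1.** *For all $K,b\ge1$ there is $q=q(d,K,b)$ with the following property. Let $a>0$, let $L$ be sufficiently large in terms of $d,R,\kappa,K,b,a$, and suppose that*
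$$\mathbb P(|\log\pi_L|>\varepsilon\log L)\le L^{-q}.\tag{3.1}$$
*Then for every $L'\in[L,L^K]$,*
$$\mathbb P\big(|\log(\pi_{L'}/\pi_L)|>a\log L\big)\le L^{-b},\tag{3.2}$$
$$\mathbb P\big(|\pi_{L'}/\pi_L-1|>L^{-\varepsilon}\big)\le L^{-\varepsilon}.\tag{3.3}$$

It is essential that $q$ does not depend on $a$.

**Proof.** We work on the torus of side $N:=\lceil L^{3K}\rceil$. Put
$$f:=\pi_{L'}/\pi_L,\qquad t:=L^{1/(8d)},\qquad M:=L^{3\varepsilon},\qquad m:=1/\min(a,\varepsilon).$$
In this proof constants may depend on $m$. Let $\Psi_y^\pm$ be the average of $f^{\pm m}$ over $B(y,t)$, and let $\Phi:=\max_{y,\pm}\Psi_y^\pm$. By Lemma 2.1, there is $C_*\ge4$ such that $\Phi^{(z)}\le4$ implies $\Phi\le C_*$. Define the events
$$\mathcal B:=\{L^{-2\varepsilon}\le\pi_L\le L^{2\varepsilon}\text{ everywhere}\},\qquad\mathcal G:=\mathcal B\cap\{\Phi\le C_*\}.$$
By (3.1) and the coupling, $\mathbb P(\mathcal B^c)\le N^dL^{-q}$. On $\mathcal G$ we have $f^{\pm m}\le Ct^d$, so
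$$f^{\pm1}\le L^{\min(a,\varepsilon)/4},\qquad M^{-1}\le\pi_L,\pi_{L'}\le M\qquad\text{everywhere}.\tag{3.4}$$

*Step 1: An energy bound on $\mathcal G$.* Let $s\ge0$, let $A$ be a connected component of $\{f>s\}$, and put $w:=(f-s)\mathbf 1_A$. We claim that
$$\sum|\nabla w|^2\le CM^4\,\#A/L.\tag{3.5}$$
Write $c(x,y):=\pi_L(x)P(x,y)$. By (2.1),
$$\Big|\sum_xc(x,y)(f(x)-f(y))\Big|=\big|(\pi_{L'}P-\pi_{L'})(y)-f(y)(\pi_LP-\pi_L)(y)\big|\le4M^2/L.$$
If $y\in A$ and $|x-y|\le R$, then $w(y)-w(x)\le f(y)-f(x)$. Consequently
$$\sum_{x,y}c(x,y)(w(y)-w(x))^2=2\sum_{x,y}c(x,y)w(y)(w(y)-w(x))+\sum(\pi_L-\pi_LP)w^2\le CM^3\,\#A/L.$$
Now (2.3) gives (3.5). Exchanging the roles of $\pi_L$ and $\pi_{L'}$ gives the same bound for $1/f$.

Let $x_0$ maximize $f$. Then $f(x_0)\ge1$, because $\sum\pi_L=\sum\pi_{L'}$. Take $s=f(x_0)/2$, and let $A$ be the component containing $x_0$. If $\#A\le t$, then $w$ vanishes within $t$ steps of $x_0$ along a coordinate line. This would give $1/4\le w(x_0)^2\le CM^4t^2/L$, which is false for large $L$.

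Hence $\#A>t$. By connectedness, $A$ has at least $t/R$ sites in $B(x_0,t)$, so $(t/R)s^m\le C\Phi t^d$. The same argument applies to $1/f$, and we conclude that
$$f^{\pm m}\le Ct^{d-1}\qquad\text{everywhere, on }\mathcal G.\tag{3.6}$$

*Step 2: The effect of single variables.* Let $\Psi$ be any of the $\Psi_y^\pm$. We claim that on $\mathcal G$,
$$\sum_z(\Psi^{(z)}-\Psi)^2\le L^{-4\gamma}.\tag{3.7}$$
Consider $\Psi=\Psi_y^+$; the other sign is identical. Let $\delta_z(x):=|\log f^{(z)}(x)-\log f(x)|$. Since $\delta_z\le C$,
$$|\Psi^{(z)}-\Psi|\le Ct^{-d}\sum_{x\in B(y,t)}f(x)^m\,\delta_z(x).$$
Split this sum according to whether $|x-z|\le r:=t^{1/(4d)}$.

By (3.6), the part with $|x-z|\le r$ is at most $Cr^d/t$ for each $z$. Its sum over $z$ is at most $Cr^d\Psi$. The sum of its squares is therefore at most $Cr^{2d}/t=Ct^{-1/2}$.

For the other part, use Minkowski's inequality and apply (2.8) to both $L$ and $L'$. The sum of its squares is at most
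$$C\Psi^2M^8r^{-1/3}\le CL^{24\varepsilon-1/(96d^2)}.$$
Both bounds are $o(L^{-4\gamma})$, which proves (3.7).

*Step 3: Concentration of the maximum.* Let $Z:=\min(\Phi,4)$. Suppose that $\xi\in\mathcal B$ and $Z>Z^{(z)}$ for some $z$. Then $\xi\in\mathcal G$. Moreover $Z-Z^{(z)}\le\Psi-\Psi^{(z)}$, where $\Psi$ attains the maximum $\Phi$ at $\xi$. Hence
$$\sum_z(Z-Z^{(z)})_+^2\le L^{-4\gamma}+16N^d\,\mathbf 1_{\mathcal B^c}.$$
Let $b'\ge b+1$, to be fixed below. Apply (B.2) with $k>b'/\gamma$, and choose $q=q(d,K,b')$ so large that the second term has $L^{k/2}$-norm at most $L^{-4\gamma}$. Markov's inequality gives
$$\mathbb EZ\le2\quad\Longrightarrow\quad\mathbb P(\mathcal B^c\cup\{\Phi>3\})\le L^{-b'}.\tag{3.8}$$

*Step 4: Improvement of the mean.* Suppose that $\mathbb EZ\le2$. We show that $\mathbb EZ\le3/2$.

Let $w^\pm:=\mathbb E\min(\Psi_0^\pm,4)$. For each variable $\min(\Psi_y^\pm,4)$, the sum of squared changes is at most $L^{-4\gamma}$ on $\mathcal B\cap\{\Phi\le3\}$, and at most $16N^d$ always. Apply (B.2) to both tails, with a sufficiently large $k=k(d,K)$, and then fix $b'=b'(d,K,b)$ sufficiently large. By (3.8) and a union bound over $y$, the event
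$$\mathcal H:=\mathcal B\cap\{\Phi\le3\}\cap\{|\Psi_y^\pm-w^\pm|\le L^{-\gamma}\text{ for all }y\text{ and both signs}\}$$
has probability at least $1-1/L$.

Fix $\xi\in\mathcal H$. Call $y$ *flat* if $\operatorname{osc}_{B(y,t)}f\le L^{-1/4}$. The square of this oscillation is at most $Ct\sum_{B(y,t)}|\nabla f|^2$. By (3.5) with $s=0$, the proportion of sites that are not flat is at most
$$Ct^{d+1}M^4L^{-1/2}\le L^{-1/4}.$$
At a flat site, (3.4) gives $f(y)^{\pm m}=w^\pm+O(L^{-\gamma})$. Since $w^\pm\le4$, it follows that $f(y)=(w^+)^{1/m}+O(L^{-\gamma})$ at all flat sites.

Now use $\sum\pi_Lf=\sum\pi_L=N^d$. The sites that are not flat contribute at most $ML^{-1/4}N^d$ to either sum. Therefore
$$w^\pm=1+O(L^{-\gamma}),\qquad f(y)=1+O(L^{-\gamma})\quad\text{at all flat sites}.\tag{3.9}$$
Thus $Z=1+O(L^{-\gamma})$ on $\mathcal H$, and $\mathbb EZ\le3/2$.

*Step 5: Conclusion.* On the fixed torus, $\mathbb EZ$ is continuous in $L'\in[L,L^K]$ and equals $1$ at $L'=L$. By Step 4 it never lies in $(3/2,2]$. So $\mathbb EZ\le3/2$ for all $L'$.

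Then (3.8) and (3.4) give $\mathbb P(|\log f(0)|>\frac a4\log L)\le L^{-b}$. Translation invariance and (3.9) give $\mathbb P(|f(0)-1|>CL^{-\gamma})\le L^{-1}+L^{-1/4}$. The coupling with $\mathbb Z^d$ turns these into (3.2) and (3.3). □

## 4. The construction of the invariant density

We now work on $\mathbb Z^d$. Set
$$D:=3d^2,\qquad\Gamma:=100dD,\qquad\theta:=1/\Gamma,$$
and let $H(\rho,L)$ denote the statement $\mathbb E\,e^{\rho|\log\pi_L|}\le L^\Gamma$. Given $\rho$, we write $a:=D/\rho$.

An *annulus* is a pair of finite non-empty sets $A\subset A'$. Let $h(x)$ be the probability that the unkilled walk from $x$ reaches $A$ before leaving $A'$. Thus $h=1$ on $A$ and $h=0$ outside $A'$. Define
$$j_{\rm in}:=\mathbf 1_{(A')^c}\,Ph,\qquad j_{\rm out}:=\mathbf 1_A\,(1-Ph),\qquad J_{\rm in}:=\sum_xj_{\rm in}(x),\qquad J_{\rm out}:=\sum_xj_{\rm out}(x).$$
Both sums are positive by the Assumption. We call $|\log(J_{\rm in}/J_{\rm out})|$ the *imbalance* of the annulus. It is determined by the variables $\xi_x$ for which $x$ lies within distance $2R$ of both $A'$ and $A^c$.

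Since $Ph-h=j_{\rm in}-j_{\rm out}$, every measure $\mu$ satisfies
$$\sum\mu\,j_{\rm in}-\sum\mu\,j_{\rm out}=\sum(\mu P-\mu)h.\tag{4.1}$$

Let $E_r$ be the event that some annulus with $\#A\ge r$ and $A'\subset B(0,Rr^2)$ has imbalance at least $7a\log r$. The first lemma shows that this event is unlikely. The reason is that a large annulus carries a large flux, which a few exceptional sites cannot dominate.

**Lemma 4.1.** *There is $\rho_0=\rho_0(d)$ such that for $\rho\ge\rho_0$ and $r$ sufficiently large in terms of $d,R,\kappa,\rho$, the statement $H(\rho,r^\theta)$ implies*
$$\mathbb P(|\log\pi_r|>2a\log r)\le r^{2-D},\tag{4.2}$$
$$\mathbb P(E_r)\le r^{-17D}.\tag{4.3}$$

**Proof.** Put $\ell:=r^\theta$. Markov's inequality gives
$$\mathbb P(|\log\pi_\ell|>s\log r)\le r^{1-\rho s}\qquad(s>0).\tag{4.4}$$
We use Proposition 3.1 at scale $\ell$, with $K=3d/\theta$ and $b=(17D+3d+2)/\theta$. The corresponding $q$ depends only on $d$. By (4.4) with $s=\varepsilon\theta$, hypothesis (3.1) holds if $\rho_0(d)$ is large enough. Hence
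$$\mathbb P\big(|\log(\pi_{L'}/\pi_\ell)|>a\log r\big)\le r^{-17D-3d-2}\qquad(\ell\le L'\le r^{3d}).\tag{4.5}$$
Together with (4.4) for $s=a$, this proves (4.2).

Let $B:=B(0,r^3)$, so that $\#B\le r^{3d+1}$, and let $\mu:=\pi_{r^{3d}}$. We may assume $\rho_0\ge100(17D+3d+3)$. Each of the following statements then fails with probability at most $r^{-17D-1}$:

1. $|\log\pi_\ell|\le\frac1{100}\log r$ on $B$.
2. $|\log(\mu/\pi_\ell)|\le a\log r$ on $B$.
3. At most $r^{1/100}$ sites of $B$ have $|\log\pi_\ell|>2a\log r$.

For the first two, use (4.4), (4.5) and a union bound. For the third, apply (2.5) at scale $\ell$, with $s=a\log r$ and $k=17D+1$. Here $2d\theta<1/100$ and $\#B\cdot r^{1-D}\le r^{-1}$.

Suppose that all three statements hold. Then $r^{-1/50}\le\mu\le r^{1/50}$ on $B$, and $r^{-3a}\le\mu\le r^{3a}$ outside at most $r^{1/100}$ exceptional sites of $B$.

Consider any annulus with $\#A\ge r$ and $A'\subset B(0,Rr^2)$. By (2.1), $\sum_{A'}|\mu P-\mu|=o(1)$. Put $J:=\sum\mu\,j_{\rm out}$. Then (4.1) gives $\sum\mu\,j_{\rm in}=J+o(1)$. Also,
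$$\sum_{x,y}\mu(x)P(x,y)(h(y)-h(x))^2=2\sum\mu h(h-Ph)+\sum(\mu P-\mu)h^2=2J+o(1).$$
By (2.3) and (B.1), the left side is at least $cr^{-1/50}(\#A)^{1/3}$. Hence $J\ge r^{1/4}$.

Since $0\le j_{\rm in},j_{\rm out}\le1$, the exceptional sites contribute at most $r^{1/100}$ to the unweighted sums and at most $r^{3/100}$ to the weighted sums. So both $J_{\rm in}$ and $J_{\rm out}$ lie between $(1-o(1))r^{-3a}J$ and $(1+o(1))r^{3a}J$, uniformly in the annulus. The imbalance is therefore less than $7a\log r$, and $E_r$ does not occur. □

We now show that the number of controlled moments can be doubled.

**Proposition 4.2.** *Let $\rho\ge\rho_0$. For every sufficiently large $L_0$ there is $L_1=L_1(d,R,\kappa,\rho,L_0)\ge2L_0$ such that for all $L\ge L_1$,*
$$H(\rho,\ell)\ \text{ for all }\ell\in[L_0,L/2]\quad\Longrightarrow\quad H(2\rho,L).$$

**Proof.** Fix a sign $\sigma\in\{+1,-1\}$ and put $\varphi:=\sigma\log\pi_L$. Let $A_s$ be the connected component of $0$ in $\{\varphi>s\}$, which is empty if $\varphi(0)\le s$. These sets decrease in $s$. We only consider $s\ge s_0:=3a\log L$. By (2.2), there is $c_0$ such that
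$$\text{the }2R\text{-neighborhood of }A_{s+c_0}\text{ is contained in }A_s.\tag{4.6}$$

*Step 1: Very large components.* Let $F:=\{\#A_{s_0}\ge L^{2d+1}\}$. On $F$, the ball $B(0,2RL^{2d+1})$ contains at least $L^{2d+1}$ sites with $|\log\pi_L|>s_0$. Apply (2.5) with $s=2a\log L$, and (4.2) with $r=L$. For every fixed $k$ and large $L$,
$$\mathbb P(F)\le\big(CL^{d(2d+1)+2-D}\big)^k\le L^{-k}.$$
By (2.1), $|\varphi|\le(d+1)\log L$. Taking $k\ge2\rho(d+1)$, we obtain
$$\mathbb E\big[e^{2\rho\varphi(0)_+};F\big]\le1.\tag{4.7}$$

*Step 2: Level sets form unbalanced annuli.* Let $s_0\le s'<s''<\varphi(0)$, and suppose that $A':=A_{s'}$ is finite. Put $A:=A_{s''}$. We claim that the imbalance of this annulus is at least $s''-s'$.

We have $\varphi>s''$ on the support of $j_{\rm out}$. Sites in the support of $j_{\rm in}$ lie outside the component $A'$ but within distance $R$ of it, so $\varphi\le s'$ there.

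If $\sigma=1$, then $\pi_L>1$ on $A'$, so $\pi_LP\ge\pi_L$ on $A'$ by (2.1). Now (4.1) gives $e^{s'}J_{\rm in}\ge e^{s''}J_{\rm out}$. If $\sigma=-1$, then $\pi_LP\le\pi_L$ on $A'$, and (4.1) gives $e^{-s'}J_{\rm in}\le e^{-s''}J_{\rm out}$. This proves the claim.

*Step 3: Disjoint occurrence.* Let $r_0:=L_0^{1/\theta}$ and $r_{i+1}:=r_i^2$. Let $i_*$ be the first index with $r_{i_*}\ge L^{2d+1}$. For large $L$ we have $i_*\ge1$ and
$$\prod_{i<i_*}r_i\le r_{i_*}\le L^{4d+2}.$$
For $i<i_*$ we have $r_i^\theta\in[L_0,L/2]$, so Lemma 4.1 applies to $r_i$.

Work on $F^c$. The set $S_i:=\{s\ge s_0:r_i\le\#A_s<r_{i+1}\}$ is an interval. Put $h_i:=8a\log r_i$. Let $n_i$ be the maximal number of closed intervals of length $h_i$, with disjoint interiors, that fit in $S_i$. Then $S_i$ has length at most $(n_i+1)h_i$.

If $1\le\#A_s<r_0$, then some site on a coordinate axis within distance $r_0$ of $0$ has $\varphi\le s$. By (2.2), $\varphi(0)-s\le Cr_0$. Altogether,
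$$\varphi(0)_+\le s_0+Cr_0+\sum_{i<i_*}(n_i+1)h_i.\tag{4.8}$$

For each of the $n_i$ intervals $[s,s+h_i]$, consider the annulus
$$A':=A_{s+c_0},\qquad A:=A_{s+h_i-c_0}.$$
It has $\#A\ge r_i$. Since $A'$ is connected and has fewer than $r_i^2$ sites, $A'\subset B(0,Rr_i^2)$. By Step 2, its imbalance is at least $h_i-2c_0\ge7a\log r_i$, provided that $L_0$ is large.

By (4.6), this imbalance is determined by the variables in $A_s\setminus A_{s+h_i}$. Every configuration that agrees with $\xi$ on this set therefore belongs to $E_{r_i}$. The sets belonging to different intervals are disjoint. Thus (B.3) and (4.3) give
$$\mathbb P\big(F^c,\ n_i=k_i\text{ for all }i<i_*\big)\le\prod_{i<i_*}r_i^{-17Dk_i}.$$

Since $e^{2\rho h_i}=r_i^{16D}$ and $e^{2\rho s_0}=L^{6D}$, (4.8) yields
$$\mathbb E\big[e^{2\rho\varphi(0)_+};F^c\big]\le e^{C\rho r_0}L^{6D}\prod_{i<i_*}\sum_{k\ge0}r_i^{16D-Dk}\le e^{C\rho r_0}L^{6D}\prod_{i<i_*}r_i^{17D}\le e^{C\rho r_0}L^{(68d+40)D}.$$
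Add (4.7) and sum over both signs. As $68d+40<100d$, the result is at most $L^\Gamma$ once $L$ is large in terms of $\rho$ and $L_0$. □

**Proof of Proposition 1.3.** Take $L_1$ from Proposition 4.2 with $\rho=\rho_0$. The statement $H(2\rho,L)$ implies $H(\rho,L)$. Induction over the intervals $[2^kL_1,2^{k+1}L_1]$ therefore extends (1.1) to all $L\ge L_0$.

Now apply Proposition 4.2 successively with $\rho=\rho_0,2\rho_0,4\rho_0,\dots$. For every $\rho$, it follows that $H(\rho,L)$ holds for all sufficiently large $L$. Consequently,
$$\|\pi_L^{\pm1}\|_{L^q(\mathbb P)}\le C_{q,\eta}L^\eta\qquad\text{for all }q<\infty,\ \eta>0,\ L\ge2,\tag{4.9}$$
with constants that are uniform over the rules satisfying (1.1).

In particular, Proposition 3.1 applies with $K=2$ and $a=b=1$ at all large scales. For $L'\in[L,2L]$, split according to the event in (3.3) and use Hölder's inequality:
$$\|\pi_{L'}^{\pm1}-\pi_L^{\pm1}\|_q\le2L^{-\varepsilon}\|\pi_L^{\pm1}\|_q+L^{-\varepsilon/(2q)}\big(\|\pi_L^{\pm1}\|_{2q}+\|\pi_{L'}^{\pm1}\|_{2q}\big)\le C_qL^{-\varepsilon/(4q)}.$$
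These bounds are summable along dyadic scales. So $\pi_L^{\pm1}$ converges in every $L^q$, uniformly in the rule. By (2.1), the limit $\pi$ of $\pi_L$ is an invariant density. □

## 5. The construction of the corrector function

In this section the rule satisfies (1.1), and constants may depend on it. Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mathbb Q)$, on which $P$ acts as a contraction. Put
$$\mathcal E(w):=\mathbb E\Big[\pi\sum_zp_z\,|w(z)-w(0)|^2\Big]=2\langle w,w-Pw\rangle.$$
The density $\pi$ satisfies (2.2). The Assumption and stationarity therefore give
$$\|w(x)-w(0)\|^2\le C_x\,\mathcal E(w)\qquad(x\in\mathbb Z^d).\tag{5.1}$$
As in [16], this implies that every bounded solution of $Pw=w$ is shift invariant, hence constant. Thus $\mathbb Q$ is ergodic for the environment viewed from the particle, and $\pi$ is the only invariant density.

Let $\Delta:=\sum_zzp_z$ be the local drift, let $v:=\mathbb E[\pi\Delta]$, and define $u_L:=G_L(\Delta-v)$. This is a stationary field with $|u_L|\le CL$ and $\mathbb Q$-mean zero. It solves
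$$u_L-Pu_L=\Delta-v-L^{-1}Pu_L.\tag{5.2}$$

**Lemma 5.1.** *With $\beta:=1/(8d)$, we have $\|u_L\|^2\le CL^{1-\beta}(1+\mathcal E(u_L))$.*

**Proof.** We may assume that $L$ is large. Fix a small $\eta>0$ and put $M:=L^\eta$. Couple $\mathbb Z^d$ with the torus of side $\lceil L^3\rceil$. Let $\mathcal A$ be the event that $M^{-1}\le\pi_L\le M$ everywhere on the torus and that $M^{-1}\le\pi(0)\le M$. By (4.9) and the moment bounds for $\pi^{\pm1}$, the probability of $\mathcal A^c$ decays faster than any power of $L$.

The truncated Green functions $G_L^\circ(\cdot,0)$ agree in the two settings. By (2.4), the discarded part has total mass at most $1$. On $\mathcal A$, apply (2.7), use $\sum_xG^\circ_L(x,0)\le ML$, and split at $|x|=r:=L^{1/(2d)}$. This gives
$$\sum_{x\in\mathbb Z^d}G_L(x,0)^2\le CM^4r^d+CM^3r^{-1/3}L\le CM^4L^{1-1/(6d)}.\tag{5.3}$$

Next,
$$u_L^{(z)}-u_L=G_L^{(z)}\big[\Delta^{(z)}-\Delta+(P_L^{(z)}-P_L)u_L\big],$$
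and the bracket is supported in $B(z,R)$. By Lemma 2.1,
$$|u_L^{(z)}(0)-u_L(0)|\le CG_L(0,z)\big(1+\operatorname{osc}_{B(z,2R)}u_L\big).$$
The Efron–Stein inequality and translation invariance yield
$$\mathbb E|u_L-\mathbb Eu_L|^2\le C\,\mathbb E\Big[\big(1+\operatorname{osc}_{B(0,2R)}u_L\big)^2\sum_xG_L(x,0)^2\Big]\le CM^5L^{1-1/(6d)}\big(1+\mathcal E(u_L)\big).$$
In the last step we used (5.3), $\pi(0)\ge M^{-1}$ and (5.1) on $\mathcal A$. On $\mathcal A^c$ the integrand is bounded by a fixed power of $L$.

Finally, since $u_L$ has $\mathbb Q$-mean zero,
$$\|u_L\|^2\le\mathbb E\big[\pi|u_L-\mathbb Eu_L|^2\big]\le M\,\mathbb E|u_L-\mathbb Eu_L|^2+C.$$
The lemma follows on taking $6\eta<1/(6d)-1/(8d)$. □

The Dirichlet form on the right can be removed by comparing consecutive dyadic scales, as in [19].

**Lemma 5.2.** *Along $L=2^k$, we have $\|u_L\|\le CL^{(1-\beta)/2}$, and $(u_L)$ is a Cauchy sequence for the seminorm $\mathcal E^{1/2}$.*

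**Proof.** Put $w:=u_{2L}-u_L$. The resolvent identity gives $w=(2L)^{-1}G_{2L}Pu_L$. Hence $\|w\|\le\|u_L\|$ and $\|u_{2L}\|\le2\|u_L\|$. By (5.2) and Lemma 5.1,
$$\mathcal E(w)=2\big\langle w,\,L^{-1}Pu_L-(2L)^{-1}Pu_{2L}\big\rangle\le4\|u_L\|^2/L\le CL^{-\beta}(1+\mathcal E(u_L)).$$
Thus $\alpha_k:=(1+\mathcal E(u_{2^k}))^{1/2}$ satisfies $\alpha_{k+1}\le(1+C2^{-k\beta/2})\alpha_k$ and is bounded. Both assertions follow. □

By (5.1), we may define the *corrector function*
$$\chi(x):=\lim_{k\to\infty}\big(u_{2^k}(x)-u_{2^k}(0)\big)\qquad\text{in }L^2(\mathbb Q).$$
Since $\mathbb E\pi^{-3}<\infty$, the limit also holds in $L^{3/2}(\mathbb P)$. Passing to the limit, and using (5.2) for the last identity, we obtain
$$\mathbb E\chi(x)=0,\qquad\chi(x+y)=\chi(x)+\chi(y)\circ T_x,\qquad\sum_zp_z\,(z+\chi(z))=v\quad\text{a.s.}\tag{5.4}$$

## 6. Proof of the main theorem

**Proof of Theorem 1.1(a).** Take $q_0:=2\rho_0+1$. Since $\pi G_L=L\pi$, the weights
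$$\lambda(x):=\frac{\pi(x)G_L(x,0)}{L\pi(0)}$$
sum to one, and $\pi_L(0)=\pi(0)\sum_x\lambda(x)/\pi(x)$. Translation invariance gives $\mathbb E[\pi(0)\sum_x\lambda(x)F(x)]=\mathbb E[\pi F]$ for every $F\ge0$. For $s=\pm\rho_0$, the inequalities of Jensen and Cauchy–Schwarz imply
$$\mathbb E\pi_L^s\le\mathbb E\Big[\pi(0)^s\sum_x\lambda(x)\pi(x)^{-s}\Big]\le(\mathbb E\pi^{2s-1})^{1/2}(\mathbb E\pi^{1-2s})^{1/2}.$$
The right side is finite and independent of $L$. Choose $L_0$ so large that $\sup_L\mathbb E\,e^{\rho_0|\log\pi_L|}\le L_0^\Gamma/2$, and let $L_1$ be given by Proposition 1.3.

For $L$ in a compact interval, $\pi_L$ is bounded above and below. It is also a uniform limit of polynomials in finitely many entries of $P$. Hence $p\mapsto\pi_L^{\pm1}$ is continuous from $\mathcal R$ into every $L^q(\mathbb P)$, uniformly for such $L$. So (1.1) holds on a neighborhood $U$ of $p$.

Proposition 1.3 provides the invariant densities and their moments. They depend continuously on the rule, as uniform limits of continuous maps. Uniqueness was shown in Section 5.

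**Proof of Theorem 1.1(b).** Fix a rule in $U$ and drop the primes. By (5.2),
$$\sum_{k<n}P^k(\Delta-v)=u_L-P^nu_L+L^{-1}\sum_{k=1}^nP^ku_L.$$
Choose a dyadic $L\ge2$ with $n\le L\le2n$. By Lemma 5.2, the left side has $L^2(\mathbb Q)$-norm at most $3\|u_L\|\le Cn^{(1-\beta)/2}$. Theorem B.1 and $\mathbb Q\sim\mathbb P$ now give quenched convergence to a Brownian motion with covariance matrix
$$\Sigma=\mathbb E\Big[\pi\sum_zp_z\,(z+\chi(z)-v)(z+\chi(z)-v)^{\mathsf T}\Big].$$

Non-degeneracy follows by a variant of the argument in [9]. Suppose that $\zeta\cdot\Sigma\zeta=0$. Then, almost surely,
$$\zeta\cdot\big(y-x-v+\chi(y)-\chi(x)\big)=0\qquad\text{whenever }P(x,y)>0.$$
Summing along a closed path of positive probability gives $\zeta\cdot v=0$. Summing along a path from $0$ to $e_i$ then gives $\zeta\cdot(e_i+\chi(e_i))=0$. By (5.4), taking expectations gives $\zeta_i=0$ for every $i$.

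For transience, let $j$ be a deterministic unit flow of finite energy from $0$ to infinity on $\mathbb Z^d$, which exists since $d\ge3$. The function $g=G_L(\cdot,0)$ is summable and attains its maximum at $0$. Summation by parts, Cauchy–Schwarz and (2.6) with $s=g(0)$ give
$$g(0)^2=\Big(\sum_{x,i}j(x,x+e_i)\big(g(x)-g(x+e_i)\big)\Big)^2\le C\,g(0)\sum_{x,i}j(x,x+e_i)^2\,\frac{\pi_L(0)}{\pi_L(x)}.$$
Since $\pi_L^{\pm1}$ is bounded in $L^2(\mathbb P)$, it follows that $\sup_L\mathbb EG_L(0,0)<\infty$. By monotone convergence, the expected number of visits to $0$ is finite.

**Proof of Theorem 1.1(c).** Let $u_L$ and $\chi$ belong to $p$. Invariance of $\pi'$ gives
$$\mathbb E\Big[\pi'\sum_zp'_z\big(u_L(z)-u_L(0)\big)\Big]=0.$$
Since $\pi'\in L^3(\mathbb P)$, we may pass to the limit and obtain $v'=\mathbb E[\pi'\sum_zp'_z(z+\chi(z))]$. On the other hand, (5.4) gives $v=\mathbb E[\pi'\sum_zp_z(z+\chi(z))]$. Subtracting proves (c). □

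**Proof of Corollary 1.2.** The invariant density of $p$ is bounded away from $0$ and $\infty$. For $\delta\le1/2$, the rule $p^\delta$ belongs to $\mathcal R(R,\kappa/2)$ and lies within distance $2\delta$ of $p$. Apply Theorem 1.1 in that space. The expansion of the velocity follows from (c) and the continuity of $\pi'$ in $L^3(\mathbb P)$. □

## Appendix A. Changing a single variable

**Proof of Lemma 2.1.** Let $B:=B(z,2R)$. Decomposing paths at their first and last visits to $B$, we have
$$G_L(x,y)=G^B(x,y)+\sum_{x',y'\in B}H_1(x,x')\,G_L(x',y')\,H_2(y',y).$$
All weights here are taken with respect to $P_L$. The term $G^B$ counts paths that avoid $B$. The term $H_1$ counts paths that meet $B$ only at their last site, and $H_2$ counts paths that meet $B$ only at their first site. Paths of length zero are included.

Only transitions from $B(z,R)$ depend on $\xi_z$, and these end in $B$. So $G^B$, $H_1$ and $H_2$ do not depend on $\xi_z$.

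By the Assumption, $G_L(x',y')$ is comparable to $G_L(z,z)$ for all $x',y'\in B$. Taking $x=z$ and summing over $y$, we see that $L$ is comparable to
$$G_L(z,z)\sum_{y'\in B}\sum_yH_2(y',y).$$
Hence $G_L(z,z)$, and with it $G_L(x,y)$, is comparable to a quantity that does not depend on $\xi_z$. □

## Appendix B. Some quoted results

*The Sobolev inequality.* For $d\ge3$, there is $C=C(d)$ such that
$$\Big(\sum_x|w(x)|^{2d/(d-2)}\Big)^{1-2/d}\le C\sum_x|\nabla w(x)|^2\tag{B.1}$$
for finitely supported $w$ on $\mathbb Z^d$, and for $w$ of mean zero on any torus.

*Moment inequalities* ([7], Theorem 2). Let $Z$ be a bounded function of finitely many independent variables $\xi_z$. Let $Z^{(z)}$ be obtained by resampling $\xi_z$ independently, and put $V^\pm:=\mathbb E[\sum_z(Z-Z^{(z)})_\pm^2\mid\xi]$. For $k\ge2$,
$$\|(Z-\mathbb EZ)_\pm\|_k\le\big(3k\,\|V^\pm\|_{k/2}\big)^{1/2}.\tag{B.2}$$
We also use the Efron–Stein inequality $\operatorname{Var}Z\le\frac12\sum_z\mathbb E(Z-Z^{(z)})^2$, which holds for square-integrable functions of countably many independent variables.

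*The van den Berg–Kesten–Reimer inequality* ([22], in the form given in [1]). Let $F_1,\dots,F_n$ be Borel subsets of $[0,1]^S$, with $S$ finite. They *occur disjointly* at $\xi$ if there are disjoint sets $S_1,\dots,S_n\subset S$ such that every configuration agreeing with $\xi$ on $S_i$ belongs to $F_i$. Then
$$\mathbb P(F_1,\dots,F_n\text{ occur disjointly})\le\prod_i\mathbb P(F_i).\tag{B.3}$$

The last result is stated for bounded steps and in the notation of Section 5.

**Theorem B.1** ([21], Theorem 2). *Let $\mathbb Q$ be invariant and ergodic for the environment viewed from the particle. Suppose that $\|\sum_{k<n}P^k(\Delta-v)\|_{L^2(\mathbb Q)}=O(n^\alpha)$ for some $\alpha<1/2$. Then, for $\mathbb Q$-a.e. environment, $(X_{\lfloor nt\rfloor}-\lfloor nt\rfloor v)/\sqrt n$ converges in quenched law to a Brownian motion. Its covariance matrix is that of the $L^2$-limit, as $L\to\infty$, of $X_1-\Delta(0)+u_L(X_1)-Pu_L(0)$, with the environment distributed according to $\mathbb Q$.*

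By (5.2) and Lemma 5.2, this limit is $X_1+\chi(X_1)-v$ in our setting.
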